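# Gradient Hölder regularity for nonlinear integral operators of p-growth in the full range of exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caffarelli, Chan and Vasseur proved that the gradient flow of $\iint\phi(u(y)-u(x))K(y-x)\,dx\,dy$ has a Hölder continuous spatial gradient when $\phi''$ is bounded above and below. We prove this when $\phi''(\tau)\asymp|\tau|^{p-2}$ and $K\asymp|z|^{-d-sp}$ is merely measurable, for all $1<p<2/(1-s)$. This range is sharp. We also prove that fractional $p$-harmonic functions are $C^{1,\alpha}_{\rm loc}$ for every $1<p<\infty$ and $0<s<1$.

## 1. Introduction

Let $d\ge1$, $1<p<\infty$, $0<s<1$ and $\Lambda\ge1$. Write $\delta_zu(x)=u(x+z)-u(x)$. We study
$$\partial_tu=\mathcal Nu+f,\qquad \mathcal Nu(x)=\mathrm{p.v.}\int_{\mathbb R^d}\phi'(\delta_zu(x))K(z)\,dz.\tag{1.1}$$
Here $\phi$ and $K$ are even, $\phi'$ is locally absolutely continuous, $K$ is measurable, and almost everywhere
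$$\Lambda^{-1}|\tau|^{p-2}\le\phi''(\tau)\le\Lambda|\tau|^{p-2},\qquad \Lambda^{-1}\mathbf 1_{\{|z|\le3\}}\le |z|^{d+sp}K(z)\le\Lambda .\tag{1.2}$$
The model case is the fractional $p$-Laplacian, $\mathcal N=-(-\Delta_p)^s$, where $\phi'(\tau)=J(\tau):=|\tau|^{p-2}\tau$ and $K=|z|^{-d-sp}$.

A *weak solution* in $(0,T]\times\Omega$ is a function $u\in C((0,T];L^2_{\rm loc}(\Omega))\cap L^p_{\rm loc}((0,T];W^{s,p}_{\rm loc}(\Omega))$ whose tail
$$\mathcal T(t)=\int|u(t,y)|^{p-1}(1+|y|)^{-d-sp}dy$$
is locally bounded, and which satisfies (1.1) in distributions, with $\langle\mathcal Nu,\zeta\rangle=-\frac12\iint\phi'(\delta_zu)\,\delta_z\zeta\,K\,dz\,dx$.

### Previous results

* Caffarelli, Chan and Vasseur [CCV, Theorem 2.1] proved $\nabla u\in C^\alpha$ for the Cauchy problem when $p=2$ and $f=0$. For local gradient estimates when $p=2$, see [BLS] and its references.
* Giovagnoli, Jesus and Silvestre proved interior $C^{1,\alpha}$ estimates for the model operator when $2<p<2/(1-s)$, first for stationary solutions [GJS1] and then for the evolution [GJS2].
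* Zhang [Z] treated globally bounded stationary solutions of the model equation when $d\ge2$, $1<p<2$ and $sp>p-1$.
* For $p\ge2/(1-s)$, fractional $p$-harmonic functions were known to be $C^\theta$ for all $\theta<sp/(p-2)$ [BDLMS]; see also [BS]. It is remarked in [GJS1, §1.2] that they are not expected to be Lipschitz when $p>2/(1-s)$.

Lipschitz estimates in various ranges are due to [BT, BS] in the stationary case and to [JSU, P] in the parabolic case.

### New results

For $\gamma\in[0,1]$, let $[f]_{\gamma;Q}$ be the supremum of $|f(t,x)-f(t,y)|/|x-y|^\gamma$ over $(t,x)\neq(t,y)$ in $Q$. Thus $[f]_0$ is the largest spatial oscillation.

**Theorem 1.** *Assume (1.2) and $1<p<2/(1-s)$. Let $\gamma\in[0,1]$ satisfy $\gamma>p-1-sp$. There is $\alpha=\alpha(d,s,p,\Lambda,\gamma)>0$ with the following property. Let $u$ be a weak solution of (1.1) in $(0,T]\times\Omega$, and suppose that $|u|$, $\mathcal T$, $|f|$ and $[f]_\gamma$ are at most $M$ there. Let $0<t_0\le T$.*

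*(a) If $\Omega=\mathbb R^d$, then $\|\nabla u\|_{C^\alpha([t_0,T]\times\mathbb R^d)}\le C$.*

*(b) If $\Omega=B_2$, then $\|\nabla u\|_{C^\alpha([t_0,T]\times B_1)}\le C$, provided that either $sp>p-1$ or*
$$|K(z)-K(z')|\le\Lambda|z-z'|\,|z|^{-d-sp-1}\quad\text{for }|z-z'|\le|z|/2.\tag{1.3}$$

*The constant $C$ depends only on $d,s,p,\Lambda,\gamma,M,t_0$.*

For $u_0\in L^2\cap L^\infty$, the $L^2$ gradient flow of the convex functional $\frac12\iint\phi(\delta_zu)K$ is a bounded weak solution, so (a) applies to it. When $p=2$, $L^2$ data become bounded at once [CCV, Corollary 3.2]. The gradient estimate of [CCV] is therefore the case $p=2$, $f=0$ of (a).

**Theorem 2.** *Let $1<p<\infty$ and $0<s<1$. Let $u\in W^{s,p}_{\rm loc}(\Omega)$, with finite tail, be a weak solution of $(-\Delta_p)^su=0$ in $\Omega$. Then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ for some $\alpha=\alpha(d,s,p)>0$. If $p\ge2/(1-s)$, this holds for every $\alpha<\min\{1,p-2\}$.*

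**Proposition 3.** *For the model operator with $p\ge2/(1-s)$ and $f=0$, the estimate of Theorem 1(a) fails for every $\alpha>0$.*

To my knowledge, the following parts are new:

1. The parabolic gradient estimate for every $1<p<2$, even for the model operator.
2. The gradient estimate for $p\ne2$ with merely measurable $K$ and $\phi''$.
3. The two remaining ranges of the stationary problem, namely $p<2$ with $sp\le p-1$, and $p\ge2/(1-s)$. The result in the second range runs against the expectation quoted above.

The exponent in Theorem 1 comes from compactness and is not explicit. For $p\ge2/(1-s)$, Theorem 2 is qualitative: the constants in its proof depend on the solution.

### Method and quoted results

Theorem 1 follows from a Liouville theorem for Lipschitz ancient solutions, together with an estimate that turns closeness to an affine function into closeness of gradients. The main new difficulty is that for $p<2$ the linearized kernel is unbounded even far from the diagonal. We handle this by the telescoping argument in Step 2 of Section 5. For $p\ge2/(1-s)$, Theorem 2 uses a different mechanism: the long-range part of the operator acts as a strictly monotone term of order zero.

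Several ideas are borrowed. Section 3 uses the Ishii–Lions method [IL] in the nonlocal form of [BCCI, BT], applied to $u$ minus an affine function as in [GJS1]. Blow-up to a Liouville theorem follows [S]. For the stationary singular equation it was used in [Z], which also contains the stationary form of Step 1 in Section 5. Absorbing a source by its time integral (Lemma 4.2) is a device found in [KW, GJS2].

We use two regularity results without proof.

**(R1)** [L, Theorem 1.1]. Let $p>1$, and let $k(t,x,y)$ be measurable, symmetric in $x,y$, and bounded between positive constants. Then locally bounded weak solutions of
$$\partial_tu=\mathrm{p.v.}\int J(u(y)-u(x))\,k\,|x-y|^{-d-sp}dy$$
are locally Hölder continuous.

**(R2)** Weak solutions of $(-\Delta_p)^su=0$ are locally bounded [DKP, KKP]. If $sp\le p-2$, they belong to $C^\theta_{\rm loc}$ for all $\theta<sp/(p-2)$ [BDLMS, Theorem 1.2]. The case $d=1$ follows from $d=2$ by adding a dummy variable.

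**Notation.** Put
$$\sigma=sp,\qquad\beta=\sigma+2-p<2,\qquad\gamma_0=\min\{1,p-1\}.$$
In Sections 2–6 we assume $p<2/(1-s)$, that is, $\beta>0$. Then $\gamma_0>1-\beta$, so we may assume $1-\beta<\gamma\le\gamma_0$. Constants may depend on $d,s,p,\Lambda,\gamma$. We write
$$\hat z=z/|z|,\quad D_zu=\delta_zu/|z|,\quad d\mu=|z|^{1-d-\beta}dz,\quad Q_R=[-R^\beta,0]\times\bar B_R .$$

## 2. A scale-invariant class of equations

Let $q\in\mathbb R^d$ and $\varepsilon\ge0$ satisfy $|q|+\varepsilon=1$. Let $\mathcal A(q,\varepsilon)$ be the class of measurable functions $a(z,\tau)$, locally absolutely continuous in $\tau$, such that $a(z,0)=0$, $a(-z,-\tau)=-a(z,\tau)$, and
$$\Lambda^{-1}|q\cdot\hat z+\varepsilon\tau|^{p-2}\le\partial_\tau a(z,\tau)\le\Lambda|q\cdot\hat z+\varepsilon\tau|^{p-2}\quad\text{a.e.}\tag{2.1}$$
Since $\int_0^1|b+tc|^{p-2}dt\asymp(|b|+|c|)^{p-2}$, we have
$$|a(z,\tau')-a(z,\tau)|\asymp\big(|q\cdot\hat z+\varepsilon\tau|+\varepsilon|\tau'-\tau|\big)^{p-2}|\tau'-\tau|.\tag{2.2}$$

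Put $w(z)=(|q\cdot\hat z|+\varepsilon)^{p-2}$. For some $b_0>1$, $w$ is bounded in $L^{b_0}(\mathbb S^{d-1})$ uniformly in $(q,\varepsilon)$. For $S\ge1$ and $|\tau|,|\tau'|\le S$,
$$|a(z,\tau')-a(z,\tau)|\le C_S\,w(z)\,|\tau'-\tau|^{\gamma_0}.\tag{2.3}$$
This is immediate for $p\ge2$. For $p<2$, note that the bracket in (2.2) is at least $(|q\cdot\hat z|+\varepsilon)|\tau'-\tau|/(2S)$. If $q=0$, then (2.2) shows that one can take $C_S=CS^{p-1-\gamma_0}$.

If $|\nabla u|\le S$, then $|D_zu(x)-D_zu(y)|\le2S|x-y|/|z|$. Hence
$$\int_{|z|>R}|a(z,D_zu(x))-a(z,D_zu(y))|\,d\mu\le C'_S\,R^{1-\beta-\gamma_0}|x-y|^{\gamma_0}.\tag{2.4}$$
The same bound holds over $R<|z|<R'$ if $u$ is Lipschitz only on a ball containing the points involved.

Define $N_Ru=\mathrm{p.v.}\int_{|z|<R}a(z,D_zu)\,d\mu$ weakly, by
$$\langle N_Ru,\zeta\rangle=-\frac12\iint_{|z|<R}a(z,D_zu(x))\,\delta_z\zeta(x)\,d\mu(z)\,dx .$$
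We say that $u$ *solves*
$$\partial_tu=N_1u+f\tag{2.5}$$
*in $Q_R$* if the following hold:

* $f$ is bounded and Borel, and (2.5) holds in distributions in the interior of $Q_R$;
* $u$ is continuous on $Q_{R+1}$;
* on $Q_{R+1}$, either $\nabla u$ is bounded, or $q=0$ and $u\in L^p_tW^{s,p}_x$.

Testing with truncations of $u$ is justified, as usual, by mollifying in time.

**Scaling.** Suppose $\partial_tu=N_Ru+f$. Given $r,m>0$ and $\xi\in\mathbb R^d$, put $\lambda=|q+\varepsilon\xi|+\varepsilon m$ and
$$\begin{aligned}\tilde u(t,x)&=\frac{u(\lambda^{2-p}r^\beta t,rx)-r\xi\cdot x}{rm},\\ \tilde a(z,\tau)&=\frac{\lambda^{2-p}}m\big[a(rz,\xi\cdot\hat z+m\tau)-a(rz,\xi\cdot\hat z)\big].\end{aligned}\tag{2.6}$$
Then $\tilde a\in\mathcal A\big((q+\varepsilon\xi)/\lambda,\ \varepsilon m/\lambda\big)$ with the same $\Lambda$. Moreover $\partial_t\tilde u=\tilde N_{R/r}\tilde u+\tilde f$, where
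$$\tilde f(t,x)=m^{-1}\lambda^{2-p}r^{\beta-1}f(\lambda^{2-p}r^\beta t,rx).$$
The subtracted term in $\tilde a$ does not depend on $x$, so it contributes nothing to the weak form. When $\xi=0$ and $m=1$ we write $\tilde u=u_r$.

## 3. Doubling of variables

The first lemma lets us work directly with weak solutions.

**Lemma 3.1.** *Let $u$ solve (2.5) in $Q_3$. Let $-3^\beta<t_1<\bar t\le0$, let $\bar x,\bar y\in B_3$, and let $0<\rho<1/4$. Let $\Psi$ be $C^2$ on $\mathcal U=[t_1,\bar t]\times\bar B_{2\rho}(\bar x)\times\bar B_{2\rho}(\bar y)$, with spatial second derivatives bounded by $H>0$. Suppose that $U=u(t,x)-u(t,y)-\Psi$ attains its maximum over $\mathcal U$ at $\bar Z=(\bar t,\bar x,\bar y)$. Put*
$$b_1=|q+\varepsilon\nabla_x\Psi(\bar Z)|,\qquad b_2=|q-\varepsilon\nabla_y\Psi(\bar Z)|,$$
*and assume $H\rho\le\min\{b_1,b_2\}$. Then*
$$\begin{aligned}\partial_t\Psi(\bar Z)\le{}&\int_{\rho<|z|<1}\big[a(z,D_zu(\bar t,\bar x))-a(z,D_zu(\bar t,\bar y))\big]d\mu\\&+CH\rho^{2-\beta}(b_1^{p-2}+b_2^{p-2})+\limsup_{(t,x,y)\to\bar Z}\big(f(t,x)-f(t,y)\big).\end{aligned}$$

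*Proof.* Adding $H|(t,x,y)-\bar Z|^2$ to $\Psi$, we may assume that the maximum is strict. For $l<U(\bar Z)$, let $\zeta=(U-l)_+$ on $\mathcal U$, extended by zero. Its support shrinks to $\bar Z$ as $l\uparrow U(\bar Z)$. Using the equation in $x$ and in $y$ gives
$$\begin{aligned}0<\frac12\iint\zeta(\bar t)^2=\int_{t_1}^{\bar t}\Big[&\int\langle N_1u+f,\zeta(t,\cdot,y)\rangle dy\\&-\int\langle N_1u+f,\zeta(t,x,\cdot)\rangle dx-\iint\zeta\,\partial_t\Psi\Big]dt.\end{aligned}$$

As a function of $x$, $\zeta$ is a nondecreasing function of $u-\Psi$. Since $a$ is increasing in $\tau$,
$$\langle N_\rho u,\zeta(t,\cdot,y)\rangle\le\langle N_\rho[\Psi(t,\cdot,y)],\zeta(t,\cdot,y)\rangle .$$
In the same way, $\langle N_\rho u,\zeta(t,x,\cdot)\rangle\ge\langle N_\rho[-\Psi(t,x,\cdot)],\zeta(t,x,\cdot)\rangle$.

The map $z\mapsto a(z,P\cdot\hat z)$ is odd for every $P$. So for $\varphi=\Psi(t,\cdot,y)$, near $\bar Z$,
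$$|N_\rho\varphi(x)|\le\int_{|z|<\rho}|a(z,D_z\varphi(x))-a(z,\nabla\varphi(x)\cdot\hat z)|\,d\mu\le CH\rho^{2-\beta}b_1^{p-2}.$$
Indeed, by (2.2) the integrand is at most $C|(q+\varepsilon\nabla\varphi)\cdot\hat z|^{p-2}H|z|$ if $p<2$, and at most $Cb_1^{p-2}H|z|$ if $p\ge2$. The same bound holds in $y$, with $b_2$.

The part of $N_1u$ coming from $|z|>\rho$ is a continuous function. Divide by $\iiint\zeta$ and let $l\uparrow U(\bar Z)$. ∎

Put
$$\nu=\frac{\gamma_0}{2p},\qquad\nu_*=\min\{\sigma,\ \gamma+\beta-1,\ \nu,\ \nu(2-\beta)\}>0.$$
Fix $\kappa>0$ with $1/\kappa\in\mathbb N$ and $(d+2p+6)\kappa\le\nu_*$. For $\theta\in\{0,\kappa,2\kappa,\dots,1\}$ define
$$\omega(r)=r^{\theta+\kappa}\ \text{ if }\theta\le1-2\kappa,\qquad\omega(r)=r-\tfrac1{10}r^{1+\kappa}\ \text{ if }\theta\ge1-\kappa .$$
This function is increasing and concave on $[0,8]$.

**Proposition 3.2.** *Given $M\ge1$ and $\ell\in(0,1]$, there is $r_0\in(0,1)$ such that the following holds. Let $a\in\mathcal A(q,\varepsilon)$, where $q=0$ unless $\theta=1$. Let $u$ solve (2.5) in $Q_3$, with $[u]_{\theta;Q_4}\le M$ and $[f]_{\theta\gamma;Q_3}\le M$. If*
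$$L\ge\ell,\qquad\big||q|-\varepsilon L\big|\ge\ell,\qquad[u]_{0;Q_4}\le L\omega(r_0),$$
*then $|u(t,x)-u(t,y)|\le L\omega(|x-y|)$ in $Q_1$.*

*Proof.* Take a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ on $Q_1$, and $\chi=1$ on $Q_4\setminus Q_2$. Put $\psi=8M\chi^{1/\kappa}$ and $\varphi(h)=L\omega(|h|)$. If the conclusion fails, then
$$u(t,x)-u(t,y)-\varphi(x-y)-\psi(t,x)$$
has a positive maximum over $(t,x),(t,y)\in Q_4$, at some point $(\bar t,\bar x,\bar y)$. Then $(\bar t,\bar x)\in Q_2$, and $h=\bar x-\bar y$ has length $r\in(0,r_0)$.

We show that this is impossible for small $r$. We omit $\bar t$ from the notation. Implied constants may depend on $M$ and $\ell$, but not on $L$.

*Preliminary bounds.* Put
$$S=r^{\theta-1}\ge1,\qquad E=S^{p-1}r^{1-\beta}=r^{\theta(p-1)-\sigma},\qquad P=\nabla\varphi(h).$$
The affine function $\theta\mapsto\theta\gamma-\theta(p-1)+\sigma$ equals $\sigma$ at $0$ and $\gamma+\beta-1$ at $1$. Hence
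$$r^{\theta\gamma}\le r^{\nu_*}E.\tag{3.1}$$

Positivity of the maximum gives $L\omega(r)+\psi(\bar x)\le Mr^\theta$. Therefore $r^\kappa S\lesssim|P|\lesssim S$. If $\theta=1$, then also $|P|=L+O(r^\kappa)$, and so $|q+\varepsilon P|\ge\ell/2$. In all cases,
$$r^\kappa S\lesssim|q+\varepsilon P|\lesssim S.\tag{3.2}$$
Also $\chi(\bar x)\lesssim r^{\theta\kappa}$, and therefore
$$|\nabla\psi|+|\partial_t\psi|\lesssim r^{\theta(1-\kappa)}\le r^{1-\kappa}S\quad\text{on }B_{r^{\theta\kappa}}(\bar x).\tag{3.3}$$

Maximality gives $\delta_zu(\bar x)-\delta_zu(\bar y)\le\delta_z\psi(\bar x)$. The left side is also at most $2Mr^\theta$. Using the first bound for $|z|\le r^{\theta\kappa}$ and the second otherwise, we get
$$D_zu(\bar x)-D_zu(\bar y)\lesssim r^{1-\kappa}S\qquad(|z|<1).\tag{3.4}$$

Apply Lemma 3.1 with $\Psi=\varphi(x-y)+\psi$, $\rho=r^{1+\nu}$ and $H=CS/r$. By (3.2) and (3.3), $b_1\asymp b_2=|q+\varepsilon P|$. Since $\nu>\kappa$, the condition $H\rho\le b_i$ holds for small $r$.

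*Error terms.* We have $H\rho^{2-\beta}b_i^{p-2}\lesssim r^{\nu(2-\beta)-\kappa}E$. By (3.1) and (3.3), the terms involving $f$ and $\partial_t\psi$ are $O(r^{\nu_*-\kappa}E)$.

For the integral, use (2.3), (3.4) and $|D_zu|\le M|z|^{\theta-1}$. Put $n=(\theta-1)(p-1-\gamma_0)+1-\beta$, so that $n\ge-p$ and $r^nS^{\gamma_0}=E$. The positive part of the integrand contributes at most
$$\begin{aligned}C(r^{1-\kappa}S)^{\gamma_0}\int_\rho^1t^{n-1}dt&\lesssim|\log r|\,(r^{1-\kappa}S)^{\gamma_0}(1+r^{n-\nu p})\\&\lesssim|\log r|\,\big(r^{\theta\gamma-\kappa}+r^{\gamma_0/2-\kappa}E\big).\end{aligned}$$
All these terms together are
$$O(r^{\nu_*-2\kappa}E)=O(r^{(d+2p+4)\kappa}E).\tag{3.5}$$

*The negative term.* Let
$$G=\{z:\ \tfrac12r^{1+\kappa}<|z|<r^{1+\kappa},\ |\hat z-\hat h|<r^\kappa\}.$$
For small $r$, $G\subset\{\rho<|z|<1\}$ and $\mu(G)\gtrsim r^{d\kappa}r^{1-\beta}$.

Let $z\in G$ and $|h'-h|\le|z|$. The angle between $h'$ and $z$ is $O(r^\kappa)$, and $-\omega''(|h'|)\gtrsim r^{\kappa-1}\omega'(r)$. Hence
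$$D^2\varphi(h')z\cdot z\le(-cr^\kappa+Cr^{2\kappa})\,|P|\,|z|^2/r .$$
It follows that $D_{\pm z}\varphi(h)\le\pm P\cdot\hat z-cr^{3\kappa}S$. Maximality in $x$ and in $y$ separately, together with (3.3), now gives
$$D_zu(\bar x)\le P\cdot\hat z-c'r^{3\kappa}S,\qquad D_zu(\bar y)\ge P\cdot\hat z .$$

Apply (2.2) with $\tau=P\cdot\hat z$ and $\tau'=\tau-c'r^{3\kappa}S$. If $p\le2$, the bracket there is $\lesssim S$. If $p>2$, it is at least $|(q+\varepsilon P)\cdot\hat z|$, which by (3.2) is $\gtrsim r^{2\kappa}S$ on a fixed fraction of $G$. In both cases
$$\int_G\big[a(z,D_zu(\bar x))-a(z,D_zu(\bar y))\big]d\mu\le-c\,r^{(d+2p+3)\kappa}E .$$
Together with (3.5), this contradicts Lemma 3.1 for small $r$. ∎

**Corollary 3.3.** *For $M\ge1$ and $\eta\in(0,1)$ there is $\delta>0$, independent of $(q,\varepsilon)$, with the following property. Suppose that $u$ solves (2.5) in $Q_3$, that $|\nabla u|\le1$ in $Q_4$, and that $[f]_{\gamma;Q_3}\le M$. If $[u-\xi\cdot x]_{0;Q_4}\le\delta$ for some $|\xi|\le1$, then $|\nabla u-\xi|\le\eta$ in $Q_1$.*

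*Proof.* Use (2.6) with $r=m=1$, but without rescaling time. Here $\lambda\in[\frac12,2]$, so $u-\xi\cdot x$ solves an equation in some class $\mathcal A(\tilde q,\tilde\varepsilon)$, with constant $2^{|p-2|}\Lambda$.

One of the two values $L\in\{\eta/2,\eta\}$ satisfies $\big||\tilde q|-\tilde\varepsilon L\big|\ge\eta/16$. Indeed, both do if $\tilde\varepsilon\le1/4$, and otherwise the two values of $\tilde\varepsilon L$ differ by at least $\eta/8$. Apply Proposition 3.2 with $\theta=1$. ∎

## 4. Compactness and a linear lemma

For $1<R\le\infty$ put
$$T_Ru(t,x)=\int_{1<|z|<R}\big[a(z,D_zu(t,x))-a(z,D_zu(t,0))\big]d\mu .$$
By (2.4), $[T_Ru]_{\gamma_0}\le C$ when $|\nabla u|\le1$.

An *entire solution* is a continuous function on $(-\infty,0]\times\mathbb R^d$ with bounded spatial gradient that solves
$$\partial_tu=N_1u+T_\infty u+c(t)$$
for some locally bounded $c$. Changing the splitting radius $1$ or the base point $0$ only changes $c$. So the notion is invariant under translations and under (2.6).

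**Lemma 4.1.** *Let $R_n\to\infty$, where $R_n=\infty$ is allowed, and let $a_n\in\mathcal A(q_n,\varepsilon_n)$. Suppose that $|\nabla u_n|\le1$ in $Q_{2R_n}$ and that, with nonlinearity $a_n$,*
$$\partial_tu_n=N_1u_n+T_{R_n}u_n+f_n\quad\text{in }Q_{R_n},$$
*where $f_n$ is locally bounded and $[f_n]_\gamma\to0$. After subtracting functions of $t$, a subsequence converges locally uniformly to an entire solution, for some $a\in\mathcal A(\lim q_n,\lim\varepsilon_n)$.*

*Proof.* Subtract $u_n(0,0)+\int_0^tf_n(t',0)\,dt'$. Then $f_n\to0$ locally uniformly.

By (2.3), $|\langle N_1u_n,\zeta\rangle|\le C\|\nabla\zeta\|_{L^1}$. Testing with a mollifier of radius $\delta\le1$ gives, on compact sets,
$$|u_n(t,x)-u_n(t',x)|\le2\delta+C|t-t'|/\delta .$$
So a subsequence converges locally uniformly to some $u$.

Pass to a further subsequence along which $(q_n,\varepsilon_n)\to(q,\varepsilon)$ and $a_n(\cdot,\tau)$ converges weakly in $L^{b_0}_{\rm loc}$ for every rational $\tau$. The integrated form of (2.1) passes to the limit. Hence the limits extend by continuity in $\tau$ to some $a\in\mathcal A(q,\varepsilon)$.

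Fix $(t,x)$ and a compact annulus in $z$. Approximating $z\mapsto D_zu(t,x)$ uniformly by simple functions and using (2.3), we see that $a_n(z,D_zu_n(t,x))\rightharpoonup a(z,D_zu(t,x))$ in $L^1$ of the annulus. The region $|z|<\delta$ contributes $O(\delta^{2-\beta})$ to the weak form. By (2.4), the region $|z|>1/\delta$ contributes $O(\delta^{\gamma_0+\beta-1})$. Both bounds are uniform in $n$, so dominated convergence in $(t,x)$ finishes the proof. ∎

Rescaling the time estimate in this proof shows that every entire solution with $|\nabla u|\le1$ satisfies
$$\operatorname*{osc}_{B_R(x_0)}\big(u(t,\cdot)-u(t',\cdot)\big)\le CR^{1-\beta/2}|t-t'|^{1/2}.\tag{4.1}$$

**Lemma 4.2.** *Let $|e|=1$ and $A\ge1$. Let $k\ge0$ be measurable on $(-1,0)\times B_2\times B_2$ and symmetric in $x,y$. Assume that*
$$\int_{B_2}|x-y|^2k\,dy\le A,\qquad k\ge A^{-1}|x-y|^{-d-\beta}\ \text{ when }|e\cdot(x-y)|\ge\tfrac12|x-y| .$$
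*Let $W\ge0$ be continuous on $[-1,0]\times\bar B_2$, with bounded spatial gradient. Suppose that, weakly in $(-1,0)\times B_1$,*
$$\partial_tW=\mathrm{p.v.}\int_{B_2}(W(y)-W(x))\,k\,dy+F,\qquad F\ge g(t)-AW,$$
*where $F$ and $g\ge0$ are bounded. Then $W(0,0)\ge c\int_{-\tau_0}^0g\,dt$, with $c,\tau_0\in(0,1)$ depending only on $d,\beta,A$.*

*Proof.* The function $V=e^{At}W+\int_t^0e^{At'}g\,dt'$ is a nonnegative supersolution of the equation with $F=0$. We may normalize so that $\int_{-\tau_0}^0e^{At}g\,dt=1$. Then $V(-\tau_0,\cdot)\ge1$, and it suffices to show $V(0,0)\ge1/2$.

Let $l_j=\frac12+2^{-j-1}$, $r_j=l_j/2$ and $V_j=(l_j-V)_+\le1$. Put
$$Y_j=|\{V_j>0\}\cap((-\tau_0,0)\times B_{r_j})| .$$
Take cutoffs $\eta_j$ supported in $B_{r_j}$, equal to $1$ on $B_{r_{j+1}}$, with $|\nabla\eta_j|\le C2^j$. Put $\psi_j=\eta_jV_j$. Test with $\eta_j^2V_j$ and use
$$\begin{aligned}&(V(y)-V(x))\big((\eta_j^2V_j)(x)-(\eta_j^2V_j)(y)\big)\\&\qquad\ge(\psi_j(x)-\psi_j(y))^2-V_j(x)V_j(y)(\eta_j(x)-\eta_j(y))^2 .\end{aligned}$$
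By symmetry and the second moment bound, the last term contributes at most $C4^jY_j$.

For $|\xi|\ge1$, the integral of $(1-\cos\xi\cdot z)|z|^{-d-\beta}$ over $\{|z|<1,\ |e\cdot\hat z|\ge\frac12\}$ is at least $c|\xi|^\beta$. Plancherel's theorem therefore gives
$$\sup_{-\tau_0<t<0}\|\psi_j(t)\|_{L^2}^2+\int_{-\tau_0}^0\|\psi_j\|_{H^{\beta/2}}^2dt\le C4^jY_j .$$
The Gagliardo–Nirenberg inequality $\int|\psi|^{2+2\beta/d}\le C\|\psi\|_{H^{\beta/2}}^2\|\psi\|_{L^2}^{2\beta/d}$ now yields
$$Y_{j+1}\le C^{j+1}Y_j^{1+\beta/d}.$$
Since $Y_0\le C\tau_0$, we get $Y_j\to0$ if $\tau_0$ is small. ∎

## 5. The Liouville theorem

**Theorem 5.1.** *For every entire solution, $\nabla u$ is constant in $(t,x)$.*

Fix $h\in\mathbb R^d$ and put
$$z=y-x,\qquad X=u(t,y)-u(t,x),\qquad Y=u(t,y+h)-u(t,x+h).$$
Subtracting the equation from its translate shows that $v=\delta_hu$ satisfies weakly
$$\begin{gathered}\partial_tv=\mathrm{p.v.}\int(v(y)-v(x))\,k(t,x,y)\,dy,\\ k=\frac{a(z,Y/|z|)-a(z,X/|z|)}{(Y-X)/|z|}\,|z|^{-d-\beta}.\end{gathered}\tag{5.1}$$
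The kernel is symmetric, and the integral converges at infinity by (2.4). Where $X=Y$ we may choose $k$ freely. Note also that $e\cdot\hat z\ge1/2$ whenever $|e|=1$, $x\in B_1$ and $y\in B_1(6e)$.

### The case $\varepsilon=0$

Here $|q|=1$ and $k\asymp|q\cdot\hat z|^{p-2}|z|^{-d-\beta}$. Let $W$ be either $\sup v-v$ or $v-\inf v$. Lemma 4.2 applies with $e=q$ and $g=c\int_{B_1(6q)}W$.

Put $\mathcal D_R=(-\tau_0R^\beta,0)\times B_R(6Rq)$. By scaling and translation, the average of $W$ over $(t,x)+\mathcal D_R$ is at most $CW(t,x)$. Since $W$ is bounded and $\inf W=0$, its average over $\mathcal D_R$ tends to $0$ as $R\to\infty$. Adding the two choices of $W$ gives $\sup v=\inf v$. Since $h$ is arbitrary, $\nabla u$ is constant.

### The case $\varepsilon>0$

Apply (2.6) with $\xi=-q/\varepsilon$ and $m=\|\nabla u-\xi\|_\infty$, which we may assume is positive. This reduces us to $a\in\mathcal A(0,1)$ and $\|\nabla u\|_\infty=1$.

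Let $\mathcal S$ be the set of all entire solutions with $|\nabla u|\le1$, for all $a\in\mathcal A(0,1)$. It is invariant under translations and under $u\mapsto u_r$, and it is compact in the sense of Lemma 4.1. Below, $e$ is always a unit vector.

**Step 1.** *If $u\in\mathcal S$ and $u(t,y+re)-u(t,y)=r$ for some $t$, $y$ and $r>0$, then $\nabla u(t,\cdot)\equiv e$.*

We may take $t=0$, $y=0$ and $r=1$. Lemma 3.1 with $\Psi=|x-y|$ gives
$$0\le\int_{|z|>\rho}\big[a(z,D_zu(0,e))-a(z,D_zu(0,0))\big]d\mu+C\rho^{2-\beta}.$$
The integrand is nonpositive, because $u(0,z+e)-u(0,z)\le1$. Let $\rho\to0$. Strict monotonicity of $a$ gives $u(0,z+e)-u(0,z)=1$ for all $z$. Since $|\nabla u|\le1$, this forces $\nabla u(0,\cdot)=e$.

**Step 2.** *There are $\eta_0,\tau_0,c>0$ such that the following holds. Let $u\in\mathcal S$ satisfy $|\nabla u-e|\le\eta_0$ in $Q_{10}$. For $0<h<1$ put $v=\delta_{he}u/h$ and $W=1-v\in[0,2]$. Then*
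$$W(0,0)+h^{p-1}\ge c\int_{-\tau_0}^0\int_{B_1(6e)}W.\tag{5.2}$$

Take $\eta_0\le1/4$. The function $W$ solves (5.1), with $Y=X+h(v(y)-v(x))$ and
$$k\asymp\big(|X|+h|v(y)-v(x)|\big)^{p-2}|z|^{-d-\sigma}.$$
We set $k=0$ where $X=Y=0$.

We check the hypotheses of Lemma 4.2. Always $|X|,|Y|\le|z|$. If $x,y\in B_9$ and $|e\cdot\hat z|\ge1/2$, then $|X|\ge|z|/4$. This gives the lower bound on the cone.

If $p\ge2$, then $k\lesssim|z|^{-d-\beta}$, which gives the second moment bound. If $p<2$, integrate along lines parallel to $e$, on which $\partial_eu\ge3/4$. This gives
$$\int_{B_r(x)\cap B_2}|X|^{p-2}dy\le Cr^{d+p-2}.$$
Summing over dyadic $r$ gives the second moment bound, because $p>\sigma$.

It remains to estimate the exterior term $F=I_+-I_-$. Fix $t\in[-1,0]$ and $x\in B_1$, and put
$$m=W(x)\le\eta_0,\qquad I_\pm=\int_{B_2^c}(W(y)-m)_\pm\,k\,dy .$$
For fixed $h$, both integrals are bounded by (2.4). The cone bound gives $I_+\ge c\int_{B_1(6e)}W-Cm$. We claim that, if $\eta_0$ is small,
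$$I_-\le\tfrac12I_++C(m+h^{p-1}).\tag{5.3}$$
Then Lemma 4.2, applied to $W+h^{p-1}$, proves (5.2).

If $p\ge2$ or $m=0$, then $I_-\le Cm$. So let $p<2$ and $m>0$. Put $\varpi(y)=(1+|y|^2)^{-(d+\sigma)/2}$, and regard $X$ as a function of $y$.

The map $\tau\mapsto(|X|+h\tau)^{p-2}\tau$ is increasing for $\tau>0$. The set $\{v<0\}$ lies outside $B_2$, and on it $W-m\in[\frac34,2]$. Hence
$$I_-\lesssim\int_{\{v\ge1/2\}}m(|X|+hm)^{p-2}\varpi,\qquad\int_{\{v<0\}}(|X|+h)^{p-2}\varpi\lesssim I_+ .\tag{5.4}$$

Define $\Gamma$ by $\Gamma(0)=0$ and
$$\Gamma'(\tau)=m\big((|\tau|-h)_++hm\big)^{p-2}.$$
Then $|\Gamma(\tau)|\le h^{p-1}+Cm|\tau|^{p-1}$. If $|\tau-X|\le h$, then
$$\tfrac m3(|X|+h)\le(|\tau|-h)_++hm\le|X|+hm .$$
Since $X(y+he)=X(y)+hv(y)$ and $|v|\le1$, it follows that
$$\frac{\delta_{he}(\Gamma\circ X)}h\ge\frac m2(|X|+hm)^{p-2}\mathbf 1_{\{v\ge1/2\}}-3m^{p-1}(|X|+h)^{p-2}\mathbf 1_{\{v<0\}}.$$

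Multiply by $\varpi$ and integrate over $\mathbb R^d$. On the left, move the difference onto $\varpi$. This is justified by first cutting $\varpi$ off at radius $R$, which preserves the bound $|\nabla\varpi|\lesssim(1+|y|)^{-d-\sigma-1}$, and then letting $R\to\infty$. Since $|X|\le1+|y|$ and $\beta>0$, the left side is at most
$$C\int\big(h^{p-1}+m(1+|y|)^{p-1}\big)(1+|y|)^{-d-\sigma-1}dy\le C(h^{p-1}+m).$$
With (5.4), this gives $I_-\le C\eta_0^{p-1}I_++C(m+h^{p-1})$. This proves (5.3).

**Step 3.** *If $u\in\mathcal S$ and $\nabla u(0,\cdot)\equiv e$, then $\nabla u\equiv e$ for all $t\le0$.*

By (4.1), $\operatorname{osc}_{B_R}(u(t,x)-e\cdot x)=o(R)$ as $R\to\infty$, locally uniformly in $t$. By the divergence theorem, the average of $1-\partial_eu\ge0$ over $B_R$ tends to $0$, also locally uniformly in $t$. Averaging over centres, we find points $x_n$ with
$$\int_{-n}^0\int_{B_n(x_n)}(1-\partial_eu)\le1/n .$$

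Any limit of $u(\cdot,x_n+\cdot)$ given by Lemma 4.1 therefore has gradient $e$. By Corollary 3.3 at scale $10$, we have $|\nabla u-e|\le\eta_0$ on $(0,x_n)+Q_{10}$ for some $n$.

Apply Step 2 there. Since $W(0,\cdot)=0$, letting $h\to0$ gives $\partial_eu=1$ a.e. in $(-\tau_0,0)\times B_1(x_n+6e)$. By continuity and Step 1, $\nabla u(t,\cdot)\equiv e$ for $t\in[-\tau_0,0]$. Now iterate backward in time.

**Step 4: conclusion.** For $u\in\mathcal S$ put
$$\Phi(u)=\min_{|e|=1}[u-e\cdot x]_{0;Q_{40}} .$$
This is continuous under locally uniform convergence. Fix any $\eta>0$ with $\eta+2\sqrt\eta\le\eta_0$. By Corollary 3.3 there is $\delta>0$ such that
$$\Phi(u)\le2\delta\ \Longrightarrow\ |\nabla u-e'|\le\eta\text{ in }Q_{10}\text{ for some unit vector }e'.\tag{5.5}$$

Now let $\|\nabla u\|_\infty=1$. Choose translates $u^n=u(t_n+\cdot,x_n+\cdot)$, numbers $h_n>0$ and unit vectors $e_n\to e$ such that
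$$\big(u^n(0,h_ne_n)-u^n(0,0)\big)/h_n\to1 .$$
By Lemma 4.1 and Steps 1 and 3, a subsequence of $(u^n)_{h_n}$ converges to $e\cdot x$, modulo functions of $t$. Hence $\Phi((u^n)_{Rh_n})\to0$ locally uniformly in $R\ge1$.

We claim that, for some $n$, $\Phi((u^n)_r)<\delta$ for all $r\ge h_n$. Otherwise, by continuity in $r$, there are $r_n$ with $r_n/h_n\to\infty$ such that $\bar u^n=(u^n)_{r_n}$ satisfies $\Phi(\bar u^n)=\delta$. A subsequence converges to some $\bar u\in\mathcal S$ with $\Phi(\bar u)=\delta$.

Let $e'_n$ be given by (5.5) for $\bar u^n$. The difference quotient of $\bar u^n$ at the origin, in direction $e_n$ and with step $h_n/r_n$, tends to $1$. So $e_n'\cdot e_n\ge1-2\eta$ for large $n$, and hence $|\nabla\bar u^n-e_n|\le\eta_0$ in $Q_{10}$.

Apply Step 2 with $h=h_n/r_n$. The left side of (5.2) tends to $0$, and $W\to1-\partial_e\bar u$ in distributions. So $\partial_e\bar u=1$ a.e. in $(-\tau_0,0)\times B_1(6e)$. Continuity and Steps 1 and 3 give $\Phi(\bar u)=0$, a contradiction.

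Fix $n$ as in the claim. By (4.1) and the Lipschitz bound, $\Phi(u_r)-\Phi((u^n)_r)\to0$ as $r\to\infty$. So (5.5) applies to $u_r$ for all large $r$. The oscillation of $\nabla u$ on $(-\infty,0]\times\mathbb R^d$ is therefore at most $2\eta$. Since $\eta$ can be arbitrarily small, $\nabla u$ is constant. ∎

## 6. Proof of Theorem 1

Call $u$ *$M$-normalized* if, for some $a$ in some class $\mathcal A(q,\varepsilon)$, it solves (2.5) in $Q_1$, with $|\nabla u|\le1$ in $Q_2$ and $[f]_{\gamma;Q_1}\le M$.

**Lemma 6.1.** *There is $\vartheta\in(0,1)$, independent of $M$, and there is $c_M>0$, such that every $M$-normalized $u$ satisfies*
$$\operatorname*{ess\,osc}_{[-c_M\vartheta^j,0]\times B_{c_M\vartheta^j}}\nabla u\le2^{1-j}\qquad(j\ge0).$$

*Proof.* We first show that there is $\rho_M>0$ such that every $M$-normalized $u$ satisfies $|\nabla u-\xi|\le1/2$ in $Q_{\rho_M}$, for some $|\xi|\le1$.

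Suppose that $u^n$ is a counterexample for $\rho_M=1/n$. The rescalings $(u^n)_{1/n}$ satisfy the hypotheses of Lemma 4.1, with $R_n=n$ and $[f_n]_\gamma\le Mn^{1-\beta-\gamma}\to0$. By Theorem 5.1, a subsequence converges to $\xi\cdot x$ modulo functions of $t$. Corollary 3.3 with $\eta=1/2$ gives a contradiction.

Next, for small $\rho$, write the equation as
$$\partial_tu=N_\rho u+g,\qquad g=f+\int_{\rho<|z|<1}a(z,D_zu)\,d\mu .$$
Apply (2.6) with $r=\rho$, $m=1/2$ and the vector $\xi$ just found. Then $\lambda\in[\frac14,\frac32]$. If $\rho$ is small in terms of $M$, then $|\nabla\tilde u|\le1$ in $Q_2$. By (2.4), the new right-hand side satisfies
$$[\tilde g]_{\gamma;Q_1}\le C_1(M\rho^{\gamma+\beta-1}+1)\le2C_1,$$
where $C_1$ does not depend on $M$. Thus $\tilde u$ is $2C_1$-normalized.

Iterate this. Every step after the first uses the same $\rho$, which is independent of $M$. Each step halves the bound on the oscillation of the gradient. It multiplies the radius by $\rho$ and the time length by at least $4^{-|p-2|}\rho^\beta$. ∎

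Now let $u$ be as in Theorem 1.

**Continuity.** Take concentric balls $B\subset2B\Subset\Omega$, with $B$ of radius less than $1/2$. In $B$, the equation reads
$$\partial_tu=\mathrm{p.v.}\int_{2B}J(u(y)-u(x))\,k(t,x,y)\,|x-y|^{-d-\sigma}dy+g .$$
Here $g$ is bounded, and $k$ is symmetric and bounded between positive constants.

Split the complement of $2B$ into two halves $E_\pm$ by a hyperplane through the centre. Redefine $u=\pm(M+1)$ on $E_\pm$. For $x\in B$ and $y\in E_\pm$ put
$$k(t,x,y)=k(t,y,x)=(1+g_\pm(t,x))\Big(\int_{E_\pm}\frac{|u(y')-u(x)|^{p-1}}{|x-y'|^{d+\sigma}}dy'\Big)^{-1},$$
and put $k=1$ for all remaining pairs. The exterior now contributes $(1+g_+)-(1+g_-)=g$. So the redefined function solves an equation covered by (R1) in $B$. Hence $u$ is continuous in $(0,T]\times\Omega$.

**Lipschitz bound.** Return to the original $u$. Put $a(z,\tau)=\phi'(|z|\tau)K(z)|z|^{d+\beta-1}$ for $|z|\le1$, and $a=J(\tau)/(p-1)$ otherwise. Then $a\in\mathcal A(0,1)$, with constant $\Lambda^2$. For fixed $r\le1/8$,
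$$\partial_tu=N_ru+g,\qquad g=f+\int_{|z|>r}\phi'(\delta_zu)K\,dz .$$

Let $\Omega'=\mathbb R^d$ in case (a), and let $\Omega'$ be a ball in $B_{7/4}$ in case (b). For any time interval $I$ and any $\theta\in[0,1]$,
$$[u]_{\theta;I\times\Omega'}\le C\quad\Longrightarrow\quad[g]_{\theta\gamma;I\times\Omega'}\le C'.\tag{6.1}$$
There are three cases.

* In case (a), this holds because $\phi'$ is locally $\gamma_0$-Hölder.
* In case (b) with $sp>p-1$, we replace $\gamma$ by $0$ and use that $g$ is bounded.
* In case (b) with (1.3), the function $\int_{|y-x|>r}\phi'(u(t,y)-\tau)K(y-x)\,dy$ is Lipschitz in $x\in B_{7/4}$ and $\gamma_0$-Hölder in $\tau\in[-M,M]$. This follows from the tail bound and the boundedness of $u$ near the sphere $|y-x|=r$.

Rescale by $r$ around each point. Apply Proposition 3.2 with $q=0$, $\ell=1$ and $L$ large, successively for $\theta=0,\kappa,\dots,1-\kappa$, using (6.1) each time. Each of these $1/\kappa$ steps shrinks the domain by $4r$ in space and by $(4r)^\beta$ in time. If $r$ is small, we obtain $|\nabla u|\le C_2$ for $t\ge t_0/2$, on $\mathbb R^d$ in case (a) and on $B_{3/2}$ in case (b).

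**Hölder bound.** Around any point of $[t_0,T]\times\mathbb R^d$, respectively $[t_0,T]\times B_1$, apply (2.6) with $\xi=0$, $m=C_2$ and a sufficiently small fixed $r$. By (6.1) with $\theta=1$, the result is $M'$-normalized, where $M'$ depends only on the stated quantities. Lemma 6.1 now gives the theorem, with $\alpha=\min\{1/2,\ \log2/\log(1/\vartheta)\}$. ∎

## 7. Proof of Theorem 2

If $p<2/(1-s)$, the theorem follows from (R2) and Theorem 1(b). So assume $\sigma\le p-2$, and put $\gamma_1=\min\{1,p-2\}$. In this section constants may depend on $u$.

By (R2), $u\in C^\theta_{\rm loc}(\Omega)$ for some $\theta\in(\sigma/(p-1),1)$. The integral defining $(-\Delta_p)^su$ then converges absolutely and is continuous. Hence the equation holds pointwise.

We may assume that $u$ is not a.e. constant on $\mathbb R^d$, and we work near $0\in\Omega$. There is a bounded set $E$ of positive measure, at positive distance from $0$, on which $|u-u(0)|\ge2c_0>0$. After a dilation, $\bar B_5\subset\Omega$, $E\cap B_5=\emptyset$, and $|u-u(0)|\le c_0$ on $B_5$.

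Fix $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$. For $0<\rho\le1$, $x\in B_4$ and $|\tau-u(0)|\le c_0$, put
$$G_\rho(x,\tau)=\int J(\tau-u(y))\,\frac{1-\chi((y-x)/\rho)}{|x-y|^{d+\sigma}}\,dy .$$
The equation becomes
$$G_\rho(x,u(x))=\int J(\delta_zu(x))\,\chi(z/\rho)\,|z|^{-d-\sigma}dz.\tag{7.1}$$
Differentiating under the integral gives
$$\partial_\tau G_\rho\ge A_*>0,\qquad|\nabla_xG_\rho|\le C\rho^{-1-\sigma},\qquad G_1\in C^{1,\gamma_1}.\tag{7.2}$$
The lower bound comes from the set $E$, so $A_*$ does not depend on $\rho$.

### Step 1: $u$ is Lipschitz in $B_3$

Let $|h|<1/2$, $v=\delta_hu$ and $m(R)=\max_{\bar B_R}|v|$. For $3\le r<R\le7/2$, the function
$$v(x)-4m(R)\frac{(|x|-r)_+}{R-r}$$
attains its maximum over $\bar B_R$ at a point $x$ with $|x|\le(r+R)/2$. At this point $v(x)\ge\max_{\bar B_r}v$, and
$$\delta_zv(x)\le4m(R)|z|/(R-r)\quad\text{for }|z|\le(R-r)/2.$$

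Let $\rho\le R-r$, and subtract (7.1) at $x$ from (7.1) at $x+h$. If $v(x)\ge0$, then (7.2) and $|\delta_zu|\le C|z|^\theta$ give
$$A_*v(x)\le C\rho^{-1-\sigma}|h|+C\rho^{b}\frac{m(R)}{R-r},\qquad b=\theta(p-2)+1-\sigma>0 .$$
The same argument applies to $-u$. Choosing $\rho=c(R-r)^{1+1/b}$ with $c$ small, we obtain, for some fixed $N$,
$$m(r)\le\tfrac12m(R)+C|h|(R-r)^{-N}.$$
Iterating along radii whose gaps decrease geometrically, with ratio close to $1$, gives $m(3)\le C|h|$.

### Step 2: an oscillation inequality

Fix $x_0\in B_{1/2}$ and a unit vector $e$. Constants below do not depend on either. For $i\ge-1$ put $B^i=B_{2^{-i}}(x_0)$ and
$$O_i=\operatorname*{ess\,osc}_{B^i}\partial_eu,\qquad m_i=2^{i\sigma}\big(\operatorname*{osc}_{B^i}u\big)^{p-2},$$
$$A_i=A_*+\int_{B^2\setminus B^{i-2}}\frac{|u(y)-u(x_0)|^{p-2}}{|y-x_0|^{d+\sigma}}\,dy\qquad(i\ge4).$$
By Step 1 and $\sigma\le p-2$, the numbers $O_i$ and $m_i$ are bounded. With $\vartheta=1/(1+\sigma)$, we claim that for $n\ge4$
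$$A_nO_n\le C\mathcal R_n,\qquad\mathcal R_n=2^{-n\gamma_1}+\sum_{j=3}^{n+1}\min\{2^{-j\gamma_1},m_{n-j}^\vartheta\}\,O_{n-j}.\tag{7.3}$$

Let $r=2^{-n}$, $0<h<r$, $v=\delta_{he}u/h$ and $u^{(t)}=u+t\,\delta_{he}u$. Taking the difference quotient of (7.1) with $\rho=1$ gives
$$\mathsf a(x)v(x)+\mathsf b(x)=\int k(x,y)(v(y)-v(x))\,dy,\tag{7.4}$$
where
$$k(x,y)=\frac{(p-1)\chi(y-x)}{|x-y|^{d+\sigma}}\int_0^1|u^{(t)}(y)-u^{(t)}(x)|^{p-2}dt .$$
The coefficients $\mathsf a$ and $\mathsf b$ are the averages over $t\in[0,1]$ of $\partial_\tau G_1$ and $e\cdot\nabla_xG_1$ at $(x+the,u^{(t)}(x))$. By (7.2), they are bounded in $C^{\gamma_1}$ uniformly in $h$, and $\mathsf a\ge A_*$. For $0\le i\le n$ we have
$$\operatorname*{osc}_{B^i}v\le O_{i-1},\qquad\operatorname*{osc}_{B^i}u^{(t)}\le\operatorname*{osc}_{B^{i-1}}u .$$

Let $\psi(x)=O_{n-3}(|x-x_0|-r)_+/r$. Choose a maximum point $x_+$ of $v-\psi$ and a minimum point $x_-$ of $v+\psi$, both over $\bar B^{n-2}$. They can be taken in $\bar B^{n-1}$, and
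$$v(x_+)-v(x_-)\ge\operatorname*{osc}_{B^n}v.$$

For $x,y\in B^{n-2}$ and $z=y-x$,
$$k(x,y)\le C|z|^{-d}\min\{1,m_{n-3}(r/|z|)^\sigma\}\le Cm_{n-3}^\vartheta(r/|z|)^{\sigma\vartheta}|z|^{-d}.$$
Moreover $\pm(v(y)-v(x_\pm))\le O_{n-3}|y-x_\pm|/r$. Since $\sigma\vartheta<1$,
$$\pm\int_{B^{n-2}}k(x_\pm,y)(v(y)-v(x_\pm))\,dy\le Cm_{n-3}^\vartheta O_{n-3}\le C\mathcal R_n .$$

Next let $4\le j\le n+1$, $y\in B^{n-j+1}\setminus B^{n-j+2}$ and $x\in\bar B^{n-1}$. Then $|v(y)-v(x)|\le O_{n-j}$ and
$$k(x,y)\le Cm_{n-j}(2^jr)^{-d},\qquad|k(x,y)-k(x_0,y)|\le C2^{-j\gamma_1}(2^jr)^{-d}.$$
The second bound uses Step 1 and $\sigma\le p-2$.

So in (7.4) we may freeze $\mathsf a$, $\mathsf b$ and the exterior kernel at $x_0$, at a cost of $C\mathcal R_n$:
$$\pm\Big[\mathsf a(x_0)v(x_\pm)+\mathsf b(x_0)-\int_{(B^{n-2})^c}k(x_0,y)(v(y)-v(x_\pm))\,dy\Big]\le C\mathcal R_n .$$
Adding the two inequalities gives
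$$\Big(\mathsf a(x_0)+\int_{(B^{n-2})^c}k(x_0,y)\,dy\Big)\operatorname*{osc}_{B^n}v\le C\mathcal R_n .$$
Letting $h\to0$ proves (7.3).

### Step 3: decay

Fix $0<\alpha<\gamma_1$ and put $Z_n=\max_{i\le n}2^{i\alpha}O_i$. By (7.3),
$$2^{n\alpha}O_n\le C+\Theta_nZ_{n-1},\qquad\Theta_n=\frac C{A_n}\sum_{j=3}^{n+1}2^{j\alpha}\min\{2^{-j\gamma_1},m_{n-j}^\vartheta\}.$$
Call $n$ *exceptional* if $\Theta_n>1/2$. We have $A_n\ge A_*$ and $\sum_j2^{j(\alpha-\gamma_1)}<\infty$. Hence there are $H,j_0,\delta>0$ such that every exceptional $n$ satisfies both
$$A_n\le H\qquad\text{and}\qquad m_i\ge\delta\ \text{ for some }i\in[n-j_0,n).$$

Suppose $m_i\ge\delta$ with $i\ge0$. Since $\sigma\le p-2$, we have $\operatorname{osc}_{B^i}u\ge c2^{-i}$. By Step 1, there is a ball of radius $c'2^{-i}$ on which $|u-u(x_0)|\ge\frac14\operatorname{osc}_{B^i}u$. This ball lies in the annulus $c'2^{-i}\le|y-x_0|\le2^{1-i}$. The integral of $|u(y)-u(x_0)|^{p-2}|y-x_0|^{-d-\sigma}$ over it is at least some $c''>0$.

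These annuli have bounded overlap. All but a bounded number of those with $i<n$ lie in $B^2\setminus B^{n-2}$. Therefore
$$\#\{i<n:\ m_i\ge\delta\}\le C(1+A_n).$$
So the number of exceptional $n$ is bounded, uniformly in $x_0$ and $e$.

For exceptional $n$, $O_n\le O_{n-1}$ gives $Z_n\le2Z_{n-1}$. For all other $n$, $Z_n\le\max\{Z_{n-1},2C\}$. Thus $O_n\le C2^{-n\alpha}$ for every $x_0\in B_{1/2}$, and $u$ is $C^{1,\alpha}$ near $0$. ∎

## 8. Proof of Proposition 3

Here $\beta\le0$ and $p>2$. Let $u$ be the gradient flow with initial datum $u_0=(1-|x|)_+$. The flow is an $L^\infty$ contraction, as one sees by testing the difference of two solutions $u,\tilde u$ with $(u-\tilde u-c)_+$. So $|u|\le1$ and $|\nabla u|\le1$.

Since $\sigma<p-1$, the integral $\mathcal Nu$ converges absolutely. For $v=\delta_{he}u/h$ we get, uniformly in $h$,
$$|\partial_tv|\le C+C\int_{|z|<1}|\delta_zv|\,|z|^{-d-\beta}dz.\tag{8.1}$$

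Suppose that the estimate of Theorem 1(a) held with some $\alpha>0$. For $0<t\le1$, apply it at time $t'=1$ to the solution $t^{1/(p-2)}u(tt',x)$, which is bounded by $1$. This gives
$$[\nabla u(t)]_{C^\alpha}\le Ct^{-1/(p-2)}.$$
Then (8.1) yields
$$|\partial_tv|\le C+C\int_0^1\min\{1,t^{-1/(p-2)}\rho^\alpha\}\frac{d\rho}\rho\le C\log(2/t).$$
This is integrable at $t=0$. So the continuous fields $\nabla u(t)$ converge in $L^\infty$ to $\nabla u_0$. That is impossible, because $\nabla u_0$ jumps across the unit sphere. ∎

When $p>2/(1-s)$, (8.1) gives directly $\|\nabla u(t)-\nabla u_0\|_\infty\le Ct$. In that case $u(t)$ is not even $C^1$ for small $t>0$.
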